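\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lma}[defi]{Lemma}
\newtheorem{rem}[defi]{Remark}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lm}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\narrow}{\rightharpoonup}
\newcommand{\weakstar}{\stackrel{\ast}{\rightharpoonup}}

\title{Limits of smooth incompressible flows in the plane}
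\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least action principle for an incompressible fluid in a planar domain. We show that every generalized flow of finite action in the sense of Brenier is a limit of smooth area-preserving flows, with convergence of the kinetic energy. As a first consequence, the relaxation of Arnold's distance equals Brenier's distance in two dimensions, a case left open by Ambrosio and Figalli. As a second, every measure-preserving map of the square is reached exactly, at a cost arbitrarily close to Brenier's, by a flow that is smooth before the final time.
\end{abstract}

\section{Introduction}

Since Arnold \cite{arnold} described ideal fluid motions as geodesics of volume-preserving diffeomorphisms, the least action principle for incompressible flows has attracted both geometers and analysts. Shortest paths exist between nearby smooth configurations \cite{ebin}, but in three dimensions they need not exist in general \cite{shn85}. This led Brenier \cite{brenier89,brenier99} to a convex problem in which fluid particles may split and cross.

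Let $D\subset\R^2$ be a bounded open set with Lipschitz boundary and area $|D|=1$. Let $\cU$ be the set of divergence-free fields $u\in C_c^\infty((0,1)\times D;\R^2)$, and write $X^u_t$ for the flow of $u$. Arnold's distance from the identity to a map $h$ is given by
\begin{equation}\label{eq: arnold}
\delta(h)^2\coloneqq\inf\left\{\int_0^1\int_D|u|^2\,dx\,dt\,:\,u\in\cU,\ X^u_1=h\right\}.
\end{equation}

Brenier's problem is posed for finite measures on the path space $\cC\coloneqq C([0,1];\R^2)$, with narrow convergence $\narrow$. The action of a path and of a measure are
\begin{equation}
A(\gamma)\coloneqq
\begin{cases}
\int_0^1|\dot\gamma|^2\,dt,&\text{ if }\gamma\in H^1((0,1);\R^2),\\
\infty,&\text{ otherwise,}
\end{cases}
\qquad A(\eta)\coloneqq\int_\cC A(\gamma)\,d\eta(\gamma).
\end{equation}
With $\ev_t(\gamma)=\gamma(t)$ and $\Lm$ the Lebesgue measure, the set of \emph{generalized flows} is
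\[
\cG\coloneqq\{\eta\,:\,(\ev_t)_\#\eta=\Lm|_D\text{ for all }t\in[0,1]\}.
\]
For $u\in\cU$, the law $\eta^u$ of the trajectories $t\mapsto X^u_t(x)$, $x\in D$, belongs to $\cG$, and $A(\eta^u)=\int_0^1\int_D|u|^2$. A \emph{plan} is a measure $\pi$ on $\R^2\times\R^2$ with both marginals equal to $\Lm|_D$. A measure-preserving map $h:D\to D$ defines the plan $\pi_h\coloneqq(\id,h)_\#\Lm|_D$. Brenier's distance is given by
\begin{equation}\label{eq: brenier}
\bar\delta(\pi)^2\coloneqq\inf\{A(\eta)\,:\,\eta\in\cG,\ (\ev_0,\ev_1)_\#\eta=\pi\}.
\end{equation}

In a cube of dimension at least three, Shnirelman \cite{shn94} proved that generalized flows ending in a diffeomorphism $h$ can be approximated, together with their action, by smooth flows ending in $h$. This fails in the square, where the braiding of trajectories makes $\delta$ unbounded \cite{eliashberg,shn94}, while $\bar\delta$ is bounded. The remaining question is whether \eqref{eq: brenier} is the relaxation of \eqref{eq: arnold}, that is, whether $\bar\delta$ equals
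\begin{equation}\label{eq: relaxed}
\delta_*(\pi)\coloneqq\inf\left\{\liminf_{k\to\infty}\delta(h_k)\,:\,\pi_{h_k}\narrow\pi\right\}.
\end{equation}
For $\pi=\pi_h$ the convergence here means $h_k\to h$ in $L^2$. Ambrosio and Figalli \cite[Section 5]{af} proved that $\delta_*=\bar\delta$ in cubes of dimension at least three, and left open whether there is a gap in dimension two. We are not aware of a later solution.

Several partial results cover the plane. Measure-preserving maps are $L^2$-limits of diffeomorphisms \cite{bg}, but this gives no sharp bound on the action. Generalized flows are limits, with their action, of curves of measure-preserving maps \cite{af}, but these maps need not be continuous. A single fluid surrounded by vacuum can nearly follow a Wasserstein geodesic by breaking into droplets \cite{lps}. The more recent equivalence of $\delta$ with the $L^2$-distance \cite{sz} again requires three dimensions.

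We show that there is no gap, and then that the endpoint can be attained exactly.

\subsection{The relaxed action}

Our first result identifies Brenier's action as the relaxation of the kinetic energy of smooth planar flows.

\begin{thm}\label{thm: main}
Let $D\subset\R^2$ be bounded and open with Lipschitz boundary and $|D|=1$. Then the following hold.
\begin{itemize}
\item[] \emph{(lower bound)} If $u_k\in\cU$ and $\eta^{u_k}\narrow\eta$, then $\eta\in\cG$ and
\[
\liminf_{k\to\infty}\int_0^1\int_D|u_k|^2\,dx\,dt\geq A(\eta).
\]
\item[] \emph{(upper bound)} For every $\eta\in\cG$ with $A(\eta)<\infty$ there are $u_k\in\cU$ with $\eta^{u_k}\narrow\eta$ and
\[
\lim_{k\to\infty}\int_0^1\int_D|u_k|^2\,dx\,dt=A(\eta).
\]
\end{itemize}
\end{thm}

\begin{cor}\label{cor: no gap}
For every plan $\pi$ we have $\delta_*(\pi)=\bar\delta(\pi)$.
\end{cor}

If \eqref{eq: arnold} is defined with fields tangent to $\partial D$, the relaxation lies between $\bar\delta$ and our $\delta_*$, so the corollary covers that convention too.

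Only the upper bound is new. To see the difficulty, think of $\eta$ as finitely many interpenetrating phases. In three dimensions, phases with different horizontal velocities can be stacked in thin sheets. In the plane, thin stripes can only slide along their own direction, so one family of stripes cannot carry three phases with non-collinear velocities.

We take our strategy from the homogenization of density-constrained transport by Gladbach and Kopfer \cite{gk}. They mollify the limit curve, discretize time, insert a divergence-free microstructure that respects the density constraint, and repair the mismatches at vanishing cost. We apply this scheme to two phases at a time, and regard \emph{all other phases as a density constraint}. The two phases are replaced by a single one, with exactly their combined density and a rapidly oscillating velocity. The other phases are unaffected, so we can repeat the step on a much finer scale until only one phase is left.

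The repair has to be done differently. In \cite{gk} only densities need to converge, and particles may trade identities. Here each particle must remember its phase, so we sort the particles by an actual smooth flow.

\subsection{Exact endpoints}

Our second result shows that the planar obstruction disappears as soon as the flow may be singular at one instant. Let $\cU_1$ be the set of divergence-free $u\in C^\infty([0,1)\times D;\R^2)\cap L^2$ whose restriction to $[0,T]\times D$ has compact support for every $T<1$. For such $u$ almost every trajectory has finite action. Hence $X^u_1\coloneqq\lim_{t\uparrow1}X^u_t$ exists almost everywhere, and $\eta^u\in\cG$ is well defined.

\begin{thm}\label{thm: exact}
Let $D=(0,1)^2$, let $h:D\to D$ be measure-preserving, and let $\eta\in\cG$ satisfy $A(\eta)<\infty$ and $(\ev_0,\ev_1)_\#\eta=\pi_h$. Then there are $u_k\in\cU_1$ with $X^{u_k}_1=h$ almost everywhere, $\eta^{u_k}\narrow\eta$ and $A(\eta^{u_k})\to A(\eta)$. In particular,
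\[
\bar\delta(\pi_h)^2=\inf\left\{\int_0^1\int_D|u|^2\,dx\,dt\,:\,u\in\cU_1,\ X^u_1=h\text{ almost everywhere}\right\}.
\]
\end{thm}

\begin{rem}
Since $\delta$ is unbounded and $\bar\delta$ is bounded, $\cU_1$ cannot be replaced by $\cU$, even if $h=X^u_1$ for some $u\in\cU$. We make no claim about the value of $\delta$ itself, or about the existence of minimizers in \eqref{eq: arnold}.
\end{rem}

Section \ref{sec: compactness} collects standard facts, including the lower bound. In Section \ref{sec: rearrangements} we show that microscopic rearrangements are asymptotically free, and in Section \ref{sec: mixtures} we use them to treat two phases. Theorem \ref{thm: main} and Corollary \ref{cor: no gap} are proved in Section \ref{sec: relaxation}, and Theorem \ref{thm: exact} in Section \ref{sec: endpoint}.

\section{Compactness}\label{sec: compactness}

\begin{lma}\label{lma: compactness}
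The following statements hold.
\begin{enumerate}
\item[(i)] $A$ is narrowly lower semicontinuous, $\cG$ is closed, and $\{\eta\in\cG:A(\eta)\leq C\}$ is compact for every $C<\infty$.
\item[(ii)] For measure-preserving maps $h_k,h$, we have $\pi_{h_k}\narrow\pi_h$ if and only if $h_k\to h$ in $L^2(D)$.
\end{enumerate}
\end{lma}

\begin{proof}
(i) The action is lower semicontinuous on $\cC$ and each $\ev_t$ is continuous, which gives the first two claims. Every $\eta\in\cG$ is concentrated on paths in $\overline D$. Among these paths the sublevel sets of $A$ are compact by the Arzel\`a--Ascoli theorem. Markov's inequality and Prokhorov's theorem give the third claim.

(ii) Convergence in $L^2$ clearly implies convergence of the plans. Conversely, if $f$ is bounded and continuous, testing with $|y-f(x)|^2$ gives $\|h_k-f\|_{L^2}\to\|h-f\|_{L^2}$. Thus $\limsup_k\|h_k-h\|_{L^2}\leq2\|h-f\|_{L^2}$, and the right-hand side is arbitrarily small.
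\end{proof}

Part (i) contains the lower bound in Theorem \ref{thm: main}. For the upper bound we introduce
\begin{equation}\label{eq: E}
E(\eta)\coloneqq\inf\left\{\liminf_{k\to\infty}A(\eta^{u_k})\,:\,u_k\in\cU,\ \eta^{u_k}\narrow\eta\right\}.
\end{equation}
Narrow convergence is metrizable, so $E$ is lower semicontinuous and the infimum is attained whenever it is finite. Since $E\geq A$, it remains to prove that $E\leq A$ on $\cG$.

It is convenient to allow jumps in time. Let $U\subset\R^2$ be bounded and open, and let $I$ be a compact interval. We call $z:I\times\R^2\to\R^2$ \emph{piecewise smooth in $U$} if it vanishes outside $I\times K$ for some compact $K\subset U$, and $I$ splits into finitely many intervals on each of which $z$ is smooth up to the endpoints. We denote flows by the corresponding capital letter, here $Z_t$, and start them at the left endpoint of $I$.

The jumps are easily removed. Take smooth $\chi_n:I\to[0,1]$ which vanish near the finitely many endpoints and tend to $1$ almost everywhere. Then $\chi_nz$ is smooth with compact support, and it is divergence-free if $z$ is. By Gronwall's lemma its flow converges uniformly to that of $z$. We call this a \emph{time cutoff}.

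\section{Local rearrangements}\label{sec: rearrangements}

Moving a fluid by exchanging neighboring squares is an idea of Shnirelman \cite{shn85}. To count the exchanges we use the following theorem of Alon, Chung and Graham \cite{acg}, which is their bound $3n$ on the routing number of the square grid.

\begin{thm}[\cite{acg}]\label{thm: routing}
Every permutation of the cells of an $n\times n$ grid is a product of $3n$ permutations, each of which exchanges some disjoint pairs of cells with a common side and fixes all other cells.
\end{thm}

\begin{lma}\label{lma: square}
Let $q$ be an open square of side $r$, let $B,B'\subset q$ be Borel sets, and let $\sigma>0$. Then there is a divergence-free field $y$ on $[0,1]$, piecewise smooth in $q$, with $|y|\leq12r$ and
\[
|Y_1(B)\triangle B'|\leq\big||B|-|B'|\big|+\sigma .
\]
\end{lma}

\begin{proof}
\emph{Step 1:} We exchange the two unit squares that make up $R=(-1,1)\times(-\frac12,\frac12)$. For an even integer $p$, let
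\[
\|x\|\coloneqq(x_1^p+(2x_2)^p)^{1/p},\qquad O\coloneqq\{\|x\|<1\}\subset R,\qquad H(x)\coloneqq\tfrac12\|x\|^2.
\]
Away from the origin $H$ is smooth, and $|\nabla H|\leq2$ in $O$. The orbits of $\nabla^\perp H=(\partial_2H,-\partial_1H)$ are the curves $\{H=s\}$, and all of them have period $\frac{d}{ds}|\{H<s\}|=2|O|$. The map $x\mapsto-x$ commutes with the flow and restricts to an involution without fixed points on each orbit. It is therefore the shift by half a period.

For $\chi\in C_c^\infty((0,1);[0,1])$, the field $|O|\chi(\|x\|)\nabla^\perp H$ is smooth, divergence-free, compactly supported in $R$, and bounded by $4$. Its time-one map is $x\mapsto-x$ on $\{\chi(\|x\|)=1\}$. For suitable $p$ and $\chi$, this set fills $R$ up to an arbitrarily small area. So the two squares are exchanged to any accuracy, with a speed bound that does not depend on the accuracy.

\emph{Step 2:} Divide $q$ into $n^2$ equal cells. For large $n$ there are unions of cells $B_n,B_n'$ with $|B\triangle B_n|,|B'\triangle B'_n|\leq\sigma/5$. Choose a permutation $P$ of the cells such that one of $P(B_n)$ and $B_n'$ contains the other. Then
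\[
|P(B_n)\triangle B_n'|\leq\big||B|-|B'|\big|+2\sigma/5.
\]
Factor $P$ by Theorem \ref{thm: routing}, and carry out each factor in time $1/(3n)$ using rescaled copies of the field from Step 1. The speed is at most $4\cdot\frac rn\cdot3n=12r$. There are finitely many exchanges and all maps preserve area. Hence we can ensure that $Y_1$ sends every point outside a set of area $\sigma/5$ to the cell prescribed by $P$. Then $|Y_1(B_n)\triangle P(B_n)|\leq\sigma/5$, and adding the four errors proves the claim.
\end{proof}

\begin{lma}\label{lma: rearrangement}
Let $U\subset\R^2$ be bounded and open, and let $B_k,B_k'\subset U$ be Borel sets with $\1_{B_k}-\1_{B_k'}\weakstar0$ in $L^\infty(U)$. Then there are divergence-free fields $y_k$ on $[0,1]$, piecewise smooth in $U$, with
\[
\|y_k\|_{L^\infty}\to0\qquad\text{and}\qquad|Y_{k,1}(B_k)\triangle B_k'|\to0.
\]
\end{lma}

\begin{proof}
Fix $r>0$, and let $U_r$ be the union of the finitely many open squares $q$ of the grid $r\Z^2$ that lie in $U$. For each of them $|B_k\cap q|-|B_k'\cap q|\to0$. Applying Lemma \ref{lma: square} in all these squares simultaneously, with $\sigma=1/k$, gives $|y_k|\leq12r$ and
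\[
\limsup_{k\to\infty}|Y_{k,1}(B_k)\triangle B_k'|\leq|U\setminus U_r|.
\]
The right-hand side vanishes as $r\to0$, so it suffices to let $r=r_k$ tend to $0$ slowly.
\end{proof}

\section{Two-phase mixtures}\label{sec: mixtures}

In this section $U\subset\R^2$ is any bounded open set. We consider two phases with volume fractions $\theta$ and $1-\theta$ and opposite fluxes $g$ and $-g$.

\begin{defi}
A \emph{mixture} on $I=[t_0,t_1]$ is a pair $(\theta,g)$, where $g$ is piecewise smooth in $U$,
\[
\theta_{t_0}\in C^\infty(\R^2),\qquad\theta_t=\theta_{t_0}-\int_{t_0}^t\divergence g_s\,ds,
\]
and $c\leq\theta\leq1-c$ for some $c>0$. Its velocities are
\[
z^1\coloneqq\frac g\theta,\qquad z^2\coloneqq-\frac g{1-\theta}.
\]
For a divergence-free field $z$, piecewise smooth in $U$, and a Borel set $B\subset U$, let
\begin{equation}\label{eq: defect}
\cD(z,B)\coloneqq\int_I\left(\int_{Z_t(B)}|z_t-z^1_t|^2\,dx+\int_{U\setminus Z_t(B)}|z_t-z^2_t|^2\,dx\right)dt.
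\end{equation}
The mixture is \emph{realizable} if there are such $z_k,B_k$ with $\1_{B_k}\weakstar\theta_{t_0}$ in $L^\infty(U)$ and $\cD(z_k,B_k)\to0$.
\end{defi}

The velocities $z^1,z^2$ are piecewise smooth in $U$. In particular, they are bounded and uniformly Lipschitz in space. Their flows $Z^1,Z^2$ transport the densities $\theta$ and $1-\theta$ respectively.

\begin{lma}\label{lma: properties}
Let $(\theta,g)$ be a mixture on $I$.
\begin{enumerate}
\item[(i)] Set $i(x)=1$ for $x\in B$ and $i(x)=2$ otherwise. With $C$ depending only on the mixture,
\begin{equation}\label{eq: gronwall}
\int_U\big\|Z_\cdot(x)-Z^{i(x)}_\cdot(x)\big\|_{H^1(I)}^2\,dx\leq C\,\cD(z,B).
\end{equation}
If $(z_k,B_k)$ realizes the mixture, then $\1_{Z_{k,t}(B_k)}\weakstar\theta_t$ for all $t\in I$.
\item[(ii)] If the mixture is realizable, the fields $z_k$ can be chosen in $C_c^\infty(I\times U;\R^2)$.
\item[(iii)] If $(\theta^n,g^n)$ are realizable mixtures with $\theta^n_{t_0}=\theta_{t_0}$, $\theta^n\to\theta$ uniformly and $g^n\to g$ in $L^2$, then $(\theta,g)$ is realizable.
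\item[(iv)] If the restrictions of $(\theta,g)$ to $[t_0,t_*]$ and $[t_*,t_1]$ are realizable, where $t_0<t_*<t_1$, then $(\theta,g)$ is realizable.
\end{enumerate}
\end{lma}

\begin{proof}
(i) Since $Z_t$ preserves area,
\begin{equation}\label{eq: lagrangian}
\cD(z,B)=\int_U\int_I\big|z_t-z_t^{i(x)}\big|^2(Z_t(x))\,dt\,dx.
\end{equation}
Thus $Z_\cdot(x)$ solves the equation $\dot\gamma=z^{i(x)}_t(\gamma)$ up to an error whose squared $L^2(I\times U)$-norm is $\cD(z,B)$. Gronwall's lemma gives \eqref{eq: gronwall}. For a Lipschitz function $\phi$ we obtain
\[
\lim_k\int_{B_k}\phi(Z_{k,t})\,dx=\lim_k\int_{B_k}\phi(Z^1_t)\,dx=\int_U\phi(Z^1_t)\,\theta_{t_0}\,dx=\int_U\phi\,\theta_t\,dx.
\]

(ii) Apply a time cutoff to each $z_k$ and use dominated convergence in \eqref{eq: lagrangian}.

(iii) The velocities of $(\theta^n,g^n)$ converge to $z^1,z^2$ in $L^2$. By \eqref{eq: defect}, replacing the former by the latter changes $\cD^{1/2}$ by an amount that tends to $0$ uniformly in $(z,B)$. Now take a diagonal sequence, using that the weak-$\ast$ topology is metrizable on bounded sets.

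(iv) Let $(z_k,B_k)$ and $(z_k',B_k')$ realize the two restrictions, with defects $\cD_k$ and $\cD_k'$. By (i), the indicator functions of $Z_{k,t_*}(B_k)$ and $B_k'$ have the same limit $\theta_{t_*}$. Lemma \ref{lma: rearrangement} provides fields $y_k$ with
\[
\|y_k\|_{L^\infty}\to0,\qquad m_k\coloneqq\big|Y_{k,1}(Z_{k,t_*}(B_k))\triangle B_k'\big|\to0.
\]
Choose $\tau_k\downarrow0$ with $\|y_k\|_{L^\infty}^2/\tau_k\to0$. Set $\lambda_k=\frac{t_*-t_0}{t_*-t_0-\tau_k}$ and $s_k(t)=t_0+\lambda_k(t-t_0)$, and define
\[
\tilde z_k(t)\coloneqq
\begin{cases}
\lambda_kz_k(s_k(t)),&\text{ if }t_0\leq t<t_*-\tau_k,\\
\tau_k^{-1}y_k\big((t-t_*+\tau_k)/\tau_k\big),&\text{ if }t_*-\tau_k\leq t<t_*,\\
z_k'(t),&\text{ if }t_*\leq t\leq t_1.
\end{cases}
\]
We estimate the contributions of the three intervals to $\cD(\tilde z_k,B_k)$. The first contributes at most
\[
2\lambda_k\cD_k+2\sum_{i=1}^2\int_{t_0}^{t_*-\tau_k}\int_U\big|\lambda_kz^i(s_k(t))-z^i(t)\big|^2\,dx\,dt,
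\]
which tends to $0$ because the $z^i$ are bounded and piecewise continuous. The second contributes at most $2|U|\|y_k\|_{L^\infty}^2/\tau_k+C\tau_k$. On the third, the transported set differs from $Z'_{k,t}(B_k')$ by a set of area $m_k$. So its contribution is at most $2\cD_k'+2|I|\,m_k\|z^1-z^2\|_{L^\infty}^2$. Hence $\cD(\tilde z_k,B_k)\to0$.
\end{proof}

Our microstructure is a stack of thin channels with two layers each, as in the hydrostatic interpretation of generalized flows \cite{brenier08}. It handles fluxes whose direction is locally constant.

\begin{lma}\label{lma: layers}
Let $U_1,\dots,U_J\subset U$ be disjoint open sets, $a_j\in C_c^\infty(U_j)$, and $\omega_j\in\R^2$ unit vectors. Then every mixture with the time-independent flux $g=\sum_ja_j\omega_j$ is realizable.
\end{lma}

\begin{proof}
\emph{Step 1:} Let $J=1$. After a rotation, $g=ae_1$ and $\partial_t\theta+\partial_1a=0$. Fix $\beta\in C^\infty([0,1])$ with $\beta=0$ near $0$ and $\beta=1$ near $1$, and let
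\[
S(\vartheta,s)\coloneqq
\begin{cases}
\beta(s/\vartheta),&\text{ if }0\leq s\leq\vartheta,\\
\beta\big((1-s)/(1-\vartheta)\big),&\text{ if }\vartheta\leq s\leq1.
\end{cases}
\]
This function is smooth on $(0,1)\times[0,1]$. It vanishes near $s=0$ and $s=1$, and equals $1$ near $s=\vartheta$.

Let $\eps>0$. In the channel $\eps m\leq x_2<\eps(m+1)$, $m\in\Z$, we write
\[
s=x_2/\eps-m,\qquad a^m(x_1)=a(x_1,\eps m),\qquad\theta^m(t,x_1)=\theta(t,x_1,\eps m),
\]
and define, channel by channel,
\[
\psi\coloneqq\eps\,a^m\,S(\theta^m,s),\qquad z\coloneqq\nabla^\perp\psi,\qquad B_t\coloneqq\{0<s<\theta^m(t,x_1)\}.
\]
The function $\psi$ vanishes near the channel walls. So $z$ is smooth and divergence-free, and it preserves every channel. It is supported within distance $\eps$ of $\supp a$, hence in $U_1$ for small $\eps$. Near the interface $x_2=\eps m+\eps\theta^m(t,x_1)$ we have $\psi=\eps a^m$, so that
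\[
z=(0,-\eps\partial_1a^m)=(0,\eps\partial_t\theta^m).
\]
The interface therefore moves with the flow, and $Z_t(B_{t_0})=B_t$.

The second component of $z$ is bounded by $C_\beta\,\eps$. The first component is
\[
\partial_2\psi=\frac{a^m}{\theta^m}\,\beta'\Big(\frac s{\theta^m}\Big)\ \text{ in }B_t,\qquad
\partial_2\psi=-\frac{a^m}{1-\theta^m}\,\beta'\Big(\frac{1-s}{1-\theta^m}\Big)\ \text{ outside }B_t.
\]
On $I\times U$, the frozen coefficients $a^m,\theta^m$ differ from $a,\theta$ by $O(\eps)$. Integrating over each layer in $x_2$, we find
\[
\limsup_{\eps\to0}\cD(z,B_{t_0}\cap U)\leq C\int_0^1|\beta'-1|^2\,ds,
\]
with $C$ independent of $\beta$. Moreover $\1_{B_{t_0}}\weakstar\theta_{t_0}$ in $L^\infty(U)$ as $\eps\to0$. The last integral can be made arbitrarily small, so a diagonal sequence realizes the mixture. Its fields are supported in $U_1$.

\emph{Step 2:} For general $J$, let $\theta^{(j)}_t\coloneqq\theta_{t_0}-(t-t_0)\,\omega_j\cdot\nabla a_j$. This function equals $\theta_t$ in $U_j$ and $\theta_{t_0}$ elsewhere, so $(\theta^{(j)},a_j\omega_j)$ is a mixture. Step 1 realizes it by fields $z_k^{(j)}$ supported in $U_j$ and sets $B_k^{(j)}$. Take $z_k=\sum_jz_k^{(j)}$, and let $B_k$ agree with $B_k^{(j)}$ in $U_j$ and with $B_k^{(1)}$ outside $\bigcup_jU_j$. All velocities vanish outside $\bigcup_jU_j$, so $\cD(z_k,B_k)$ is the sum of the $J$ individual defects.
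\end{proof}

\begin{prop}\label{prop: mixtures}
Every mixture on $[0,1]$ with $g\in C_c^\infty([0,1]\times U;\R^2)$ is realizable.
\end{prop}

\begin{proof}
We freeze the direction of $g$ in small squares, and transport the remainder during two short bursts.

Fix $\sigma\in(0,\frac14)$. Since $g$ is uniformly continuous with compact support, there are finitely many disjoint open squares $q\subset U$, with centers $x_q$, and cutoffs $\zeta_q\in C_c^\infty(q)$ such that
\[
\Big\|g_t-\sum_q\zeta_q\,g_t(x_q)\Big\|_{L^2(U)}\leq\sigma\qquad\text{for all }t\in[0,1].
\]
Given $M\in\N$, let $\bar g_j$ be the time average of $g$ over $I_j=[\frac jM,\frac{j+1}M]$, $0\leq j<M$, and set
\[
G_j\coloneqq\sum_q\zeta_q\,\bar g_j(x_q),\qquad R_j\coloneqq\bar g_j-G_j.
\]
Then $\|R_j\|_{L^2}\leq\sigma$. Split $I_j$ into three intervals of lengths $\frac{1-2\sigma}M$, $\frac\sigma M$ and $\frac\sigma M$. On these intervals let $g^{\sigma,M}$ equal
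\[
\frac{G_j}{1-2\sigma},\qquad\frac{(R_j\cdot e_1)\,e_1}\sigma,\qquad\frac{(R_j\cdot e_2)\,e_2}\sigma,
\]
respectively. Define $\theta^{\sigma,M}_t\coloneqq\theta_0-\int_0^t\divergence g^{\sigma,M}_s\,ds$.

The fluxes $g^{\sigma,M}$ and $g$ have the same integral over each $I_j$, so $\theta^{\sigma,M}=\theta$ at the times $j/M$. Their spatial $C^1$-norms are bounded by a constant $C_\sigma$ independent of $M$. Hence
\begin{equation}\label{eq: theta error}
\sup|\theta^{\sigma,M}-\theta|\leq2C_\sigma/M,
\end{equation}
after enlarging $C_\sigma$ if necessary. On the long intervals, $\|g^{\sigma,M}_t-g_t\|_{L^2}\leq C(\sigma+1/M)$. On the short ones, whose total length is $2\sigma$, this norm is at most $1+\|g_t\|_{L^2}$. Thus
\begin{equation}\label{eq: g error}
\int_0^1\|g^{\sigma,M}_t-g_t\|_{L^2}^2\,dt\leq C(\sigma+M^{-2}),
\end{equation}
with $C$ independent of $\sigma$ and $M$.

By \eqref{eq: theta error}, $(\theta^{\sigma,M},g^{\sigma,M})$ is a mixture for large $M$. Lemma \ref{lma: layers} applies on each of the $3M$ intervals, with the squares $q$ on the long intervals and the single set $U$ on the short ones. By Lemma \ref{lma: properties}(iv), this mixture is realizable on $[0,1]$. Finally let $\sigma\to0$, with $M=M(\sigma)$ so large that the right-hand sides of \eqref{eq: theta error} and \eqref{eq: g error} tend to $0$, and apply Lemma \ref{lma: properties}(iii).
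\end{proof}

\section{The relaxation limit}\label{sec: relaxation}

We return to the domain $D$. The individual phases of an incompressible flow are compressible, and we have to merge them without changing their total density.

\begin{defi}
A \emph{phase} is a pair $(\rho,v)$, where $v\in C_c^\infty([0,1]\times D;\R^2)$ is extended by zero, $\rho\in C^\infty([0,1]\times\R^2)$ satisfies $0<\inf\rho\leq\sup\rho<\infty$, and
\[
\partial_t\rho+\divergence(\rho v)=0.
\]
Its \emph{law} $\Lambda(\rho,v)$ is the image of $\rho_0\Lm|_D$ under $x\mapsto X^v_\cdot(x)\in\cC$.
\end{defi}

The law has time marginals $\rho_t\Lm|_D$ and action $\int_0^1\int_D\rho|v|^2\,dx\,dt$.

\begin{prop}\label{prop: merging}
Let $(\rho^1,v^1)$ and $(\rho^2,v^2)$ be phases, and set $\rho=\rho^1+\rho^2$ and $\eta=\Lambda(\rho^1,v^1)+\Lambda(\rho^2,v^2)$. Then there are phases $(\rho,v_k)$ with
\[
\Lambda(\rho,v_k)\narrow\eta\qquad\text{and}\qquad A(\Lambda(\rho,v_k))\to A(\eta).
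\]
\end{prop}

\begin{proof}
\emph{Step 1:} We choose coordinates in which the total density is $1$ and the total flux is $0$. Let $w=(\rho^1v^1+\rho^2v^2)/\rho$, so that $(\rho,w)$ is a phase. The map
\[
\Psi(x)\coloneqq\Big(x_1,\int_0^{x_2}\rho_0(x_1,s)\,ds\Big)
\]
is a diffeomorphism of $\R^2$ with Jacobian $\rho_0$. Set $U\coloneqq\Psi(D)$ and $\Phi_t\coloneqq X^w_t\circ\Psi^{-1}$. Then
\[
\Phi_t(U)=D,\qquad(\Phi_t)_\#\Lm=\rho_t\Lm,\qquad\partial_t\Phi_t=w_t\circ\Phi_t.
\]
The formula
\[
z^\sharp_t\coloneqq w_t+(\nabla\Phi_t\,z_t)\circ\Phi_t^{-1}
\]
defines a bijection from $C_c^\infty([0,1]\times U;\R^2)$ to $C_c^\infty([0,1]\times D;\R^2)$, and the flow of $z^\sharp$ is $\Phi_t\circ Z_t\circ\Phi_0^{-1}$. If $\divergence z=0$, this flow pushes $\rho_0\Lm$ to $\rho_t\Lm$. In that case $(\rho,z^\sharp)$ is a phase, and its law is the image of $\Lm|_U$ under $x\mapsto(\Phi_t(Z_t(x)))_t$.

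Define $z^i$ by $(z^i)^\sharp=v^i$, and let $\theta_t\coloneqq(\rho^1_t/\rho_t)\circ\Phi_t$. This function is bounded away from $0$ and $1$. Since $(\Phi_t)_\#(\theta_t\Lm)=\rho^1_t\Lm$, the flow of $z^1$ transports $\theta$, that is, $\partial_t\theta+\divergence(\theta z^1)=0$. The identity $\rho^1(v^1-w)+\rho^2(v^2-w)=0$ becomes $\theta z^1+(1-\theta)z^2=0$. So $(\theta,\theta z^1)$ is a mixture in $U$ with velocities $z^1$ and $z^2$.

\emph{Step 2:} By Proposition \ref{prop: mixtures} and Lemma \ref{lma: properties}(ii), this mixture is realized by smooth fields $z_k$ and sets $B_k$. Let $v_k\coloneqq z_k^\sharp$. For $x\in U$ consider the paths
\[
\gamma_{k,x}(t)\coloneqq\Phi_t(Z_{k,t}(x)),\qquad\gamma^i_x(t)\coloneqq\Phi_t(Z^i_t(x))=X^{v^i}_t(\Phi_0(x)).
\]
The derivatives of $\Phi$ are bounded on bounded sets, and the $z^i$ are bounded. The chain rule and \eqref{eq: gronwall} therefore give
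\begin{equation}\label{eq: paths}
\int_{B_k}\|\gamma_{k,x}-\gamma^1_x\|_{H^1}^2\,dx+\int_{U\setminus B_k}\|\gamma_{k,x}-\gamma^2_x\|_{H^1}^2\,dx\leq C\,\cD(z_k,B_k)\to0.
\end{equation}
Let $F$ be a bounded Lipschitz function on $\cC$, or let $F=A$. In both cases $x\mapsto F(\gamma^i_x)$ is bounded and continuous on $U$. Using \eqref{eq: paths} and then $\1_{B_k}\weakstar\theta_0$, we get
\begin{align*}
\lim_k\int_UF(\gamma_{k,x})\,dx&=\lim_k\left(\int_{B_k}F(\gamma^1_x)\,dx+\int_{U\setminus B_k}F(\gamma^2_x)\,dx\right)\\
&=\int_U\theta_0F(\gamma^1_x)+(1-\theta_0)F(\gamma^2_x)\,dx=\int F\,d\eta.
\end{align*}
This proves both claims.
\end{proof}

Iterating this proposition produces nested laminates on widely separated scales, as in the theory of composites \cite{milton}.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm: main}]
We show $E\leq A$ on larger and larger subsets of $\cG$, with $E$ as in \eqref{eq: E}.

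\emph{Step 1:} Let $\cS_N\subset\cG$ be the set of sums $\sum_{i=1}^N\Lambda(\rho^i,v^i)$ of $N$ phases with $\sum_i\rho^i=1$. We claim that $E\leq A$ on $\cS_N$.

If $N=1$, then $\divergence v^1=0$, and the claim follows from a time cutoff. If $N\geq2$ and $\eta\in\cS_N$, apply Proposition \ref{prop: merging} to the first two phases and keep the others. This gives $\eta_k\in\cS_{N-1}$ with $\eta_k\narrow\eta$ and $A(\eta_k)\to A(\eta)$. By lower semicontinuity and induction,
\[
E(\eta)\leq\liminf_kE(\eta_k)\leq\lim_kA(\eta_k)=A(\eta).
\]

\emph{Step 2:} Let $\eta\in\cG$ have finite action. Assume that there is a compact $K\subset D$ such that $\eta$-almost every path is either constant or contained in $K$. We approximate $\eta$ by finitely many phases.

Fix $\eps>0$. By tightness there is a Borel partition $\cC=\Gamma_0\cup\dots\cup\Gamma_N$ with $\eta(\Gamma_0)\leq\eps$, such that $\Gamma_1,\dots,\Gamma_N$ are nonempty and have diameter at most $\eps$. Extend all paths to $\R$ by constants. Define measures $\mu^i$ and $m^i$ on $\R\times\R^2$ by
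\[
\langle\mu^i,\phi\rangle\coloneqq\int_{\Gamma_i}\int_\R\phi(t,\gamma(t))\,dt\,d\eta,\qquad
\langle m^i,\xi\rangle\coloneqq\int_{\Gamma_i}\int_0^1\xi(t,\gamma(t))\cdot\dot\gamma(t)\,dt\,d\eta,
\]
and add the Lebesgue measure of $\R\times(\R^2\setminus D)$ to $\mu^0$. Then $\partial_t\mu^i+\divergence m^i=0$, the $m^i$ are supported in $[0,1]\times K$, and $\sum_i\mu^i$ is the Lebesgue measure of $\R\times\R^2$.

For $0<\kappa<\min(1,\dist(K,\partial D))$, let $\varphi_\kappa$ be a space-time mollifier of radius $\kappa$, and set
\[
\rho^i\coloneqq(1-\kappa)\,\mu^i*\varphi_\kappa+\frac\kappa{N+1},\qquad v^i\coloneqq\frac{(1-\kappa)\,m^i*\varphi_\kappa}{\rho^i}.
\]
These are phases with $\sum_i\rho^i=1$, so $\eta_{\eps,\kappa}\coloneqq\sum_i\Lambda(\rho^i,v^i)\in\cS_{N+1}$. By the Cauchy--Schwarz inequality,
\[
\rho^i|v^i|^2(t,x)\leq\int_{\Gamma_i}\int_0^1\varphi_\kappa(t-s,x-\gamma(s))\,|\dot\gamma(s)|^2\,ds\,d\eta.
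\]
Integrating and summing gives $A(\eta_{\eps,\kappa})\leq A(\eta)$, and Step 1 yields $E(\eta_{\eps,\kappa})\leq A(\eta)$. By Lemma \ref{lma: compactness}, $\eta_{\eps,\kappa}$ converges along a sequence $\kappa\to0$ to some $\eta_\eps\in\cG$ with
\begin{equation}\label{eq: eta eps}
A(\eta_\eps)\leq E(\eta_\eps)\leq A(\eta).
\end{equation}

It remains to compare $\eta_\eps$ with $\eta$. The paths are continuous and $0\leq\rho^i\leq1$. So for every $t\in[0,1]$ we have $\rho^i_t\Lm|_D\narrow(\ev_t)_\#(\eta|_{\Gamma_i})$ as $\kappa\to0$. Let $F(\gamma)=f(\gamma(t_1),\dots,\gamma(t_l))$, where $f$ is bounded and $1$-Lipschitz in each argument. For $i\geq1$ pick $\gamma_i\in\Gamma_i$. Then
\[
\limsup_{\kappa\to0}\int|F-F(\gamma_i)|\,d\Lambda(\rho^i,v^i)\leq\sum_{j=1}^l\lim_{\kappa\to0}\int_D|x-\gamma_i(t_j)|\,\rho^i_{t_j}\,dx\leq l\eps\,\eta(\Gamma_i).
\]
The same bound holds for $\int_{\Gamma_i}|F-F(\gamma_i)|\,d\eta$. For every $i\geq0$, the mass of $\Lambda(\rho^i,v^i)$ tends to $\eta(\Gamma_i)$. Summing over $i$, we obtain
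\[
\left|\int F\,d\eta_\eps-\int F\,d\eta\right|\leq2(l+\sup|f|)\,\eps.
\]
By \eqref{eq: eta eps} the family $(\eta_\eps)$ is relatively compact. Every limit point as $\eps\to0$ has the finite-dimensional distributions of $\eta$. Hence $\eta_\eps\narrow\eta$, and $E(\eta)\leq A(\eta)$.

\emph{Step 3:} Let $\eta\in\cG$ be any flow of finite action. Cover $\partial D$ by open rectangles $Q_1,\dots,Q_J$ such that $D\cap Q_j$ is the region above a Lipschitz graph, with upward direction $\nu_j$. Take nonnegative $\phi_j\in C_c^\infty(Q_j)$ with $\sum_j\phi_j>0$ on $\partial D$.

For small $s>0$, the map $T_j=\id+s\phi_j\nu_j$ is a diffeomorphism of $\R^2$ with $T_j(D)\subset D$. It moves $x\in\partial D$ into $D$ if $\phi_j(x)>0$, and fixes $x$ otherwise. So $T=T_J\circ\dots\circ T_1$ maps $\overline D$ onto a compact set $K\subset D$, and $T\to\id$ in $C^1$ as $s\to0$.

With $\lambda=\min(1,\inf\det\nabla T)$, the measure $\Lm|_D-\lambda T_\#(\Lm|_D)$ is nonnegative and has mass $1-\lambda\to0$. Let $\eta_s$ be the image of $\lambda\eta$ under $\gamma\mapsto T\circ\gamma$, plus constant paths distributed according to this measure. Then $\eta_s\in\cG$ satisfies the assumption of Step 2. Moreover $\eta_s\narrow\eta$ and $A(\eta_s)\leq\operatorname{Lip}(T)^2A(\eta)$. Therefore
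\[
E(\eta)\leq\liminf_{s\to0}E(\eta_s)\leq A(\eta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: no gap}]
If $\delta_*(\pi)<\infty$, choose $u_k\in\cU$ whose time-one maps $h_k$ satisfy $\pi_{h_k}\narrow\pi$, with $A(\eta^{u_k})\to\delta_*(\pi)^2$. By Lemma \ref{lma: compactness}, a subsequence of $\eta^{u_k}$ converges to a competitor in \eqref{eq: brenier} with action at most $\delta_*(\pi)^2$. So $\bar\delta\leq\delta_*$.

Conversely, let $\eta$ be a competitor in \eqref{eq: brenier} with finite action, and let $u_k$ be given by Theorem \ref{thm: main}. The maps $h_k=X_1^{u_k}$ satisfy $\pi_{h_k}\narrow\pi$ and $\delta(h_k)^2\leq A(\eta^{u_k})\to A(\eta)$. So $\delta_*\leq\bar\delta$.
\end{proof}

\section{The endpoint problem}\label{sec: endpoint}

Throughout this section $D=(0,1)^2$. We first need that plans close to the identity are cheap. Estimates of this kind go back to Brenier \cite{brenier89} and Shnirelman \cite{shn94}, see also \cite{baradat}. We include a short proof with a crude exponent.

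\begin{lma}\label{lma: continuity}
There is a constant $C_0$ such that every plan $\pi$ satisfies
\[
\bar\delta(\pi)\leq2\qquad\text{and}\qquad\bar\delta(\pi)\leq C_0\left(\int|x-y|\,d\pi\right)^{1/5}.
\]
\end{lma}

\begin{proof}
\emph{Step 1:} For random points $x,y$, each uniform in $D$, write $\bar\delta(x,y)$ for the value of $\bar\delta$ at their joint law. This is symmetric by time reversal, and
\[
\bar\delta(x,y)\leq\bar\delta(x,z)+\bar\delta(z,y)
\]
for every uniform $z$ on the same probability space. Indeed, given competitors for the two terms on the right, draw one path from each, conditioned on the endpoints $(x,z)$ and $(z,y)$. Run them on $[0,s]$ and $[s,1]$, and optimize in $s$. Also, $\bar\delta^2$ is convex in the plan, since \eqref{eq: brenier} is a linear problem.

Let $\Pi(x)=(\dist(x_1,2\Z),\dist(x_2,2\Z))$ be the $1$-Lipschitz map that folds $\R^2$ onto $\overline D$. Let $x$ be uniform in $D$, and let $\xi$ be independent of $x$, with a law that is even in each coordinate. Then $\Pi(x+t\xi)$ is uniform in $D$ for every $t$. To see this, note that changing the signs of the coordinates of $x$ at random does not affect the law of $\Pi(x+t\xi)$, and makes $x$ uniform modulo $2\Z^2$. The paths $t\mapsto\Pi(x+t\xi)$ thus form a generalized flow, and
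\begin{equation}\label{eq: folding}
\bar\delta(x,\Pi(x+\xi))^2\leq\mathbb E|\xi|^2.
\end{equation}
If $\xi$ is uniform in $(-1,1)^2$, then $\Pi(x+\xi)$ is independent of $x$. Taking $z$ independent of $(x,y)$ in the triangle inequality, we find $\bar\delta\leq2\sqrt{2/3}<2$.

\emph{Step 2:} Let $\ell=\int|x-y|\,d\pi$. By Step 1 we may assume $0<\ell\leq1$, as the case $\ell=0$ is trivial. Set $r=\ell^{1/5}$ and $\xi=r\xi_1$, where $\xi_1$ has a fixed Lipschitz density that is supported in $[-1,1]^2$ and even in each coordinate. Let $k(x,\cdot)$ be the density of $\Pi(x+\xi)$ for fixed $x$. Then $\int_Dk(x,z)\,dx=1$. Each $z\in D$ has nine preimages under $\Pi$ in $(-1,2)^2$, so
\[
|k(x,z)-k(y,z)|\leq Cr^{-3}|x-y|.
\]
Draw $(x,y)$ from $\pi$. Then draw $(z,z')$ from a maximal coupling of $k(x,\cdot)$ and $k(y,\cdot)$, which puts the density $\min(k(x,\cdot),k(y,\cdot))$ on the diagonal. Both $z$ and $z'$ are uniform, and $\bar\delta(x,z),\bar\delta(z',y)\leq\sqrt2r$ by \eqref{eq: folding}. With $s\coloneqq Cr^{-3}\ell=Cr^2$, we have
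\[
\int\min(k(x,\cdot),k(y,\cdot))\,d\pi\geq1-s\qquad\text{almost everywhere in }D.
\]
If $s<1$, the law of $(z,z')$ is therefore $(1-s)\pi_{\id}+s\pi'$ for some plan $\pi'$. Convexity gives $\bar\delta(z,z')^2\leq4s$. This bound also holds if $s\geq1$. The triangle inequality now yields $\bar\delta(\pi)\leq C_0r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: exact}]
Fix $\eps\in(0,\frac12)$. For $j\geq1$ let $\tau_j=\eps2^{-j}$, and choose $\ell_j\in(0,2^{-j})$ with $C_0\ell_j^{1/5}<\tau_j$.

By Theorem \ref{thm: main} and Lemma \ref{lma: compactness}(ii), there is $u^0\in\cU$ with the following properties. The law $\eta^{u^0}$ is within distance $\eps$ of $\eta$ in a fixed metric for narrow convergence, $A(\eta^{u^0})\leq A(\eta)+\eps$, and $h_0\coloneqq X_1^{u^0}$ satisfies $\|h_0-h\|_{L^1}\leq\ell_1$.

Suppose that $h_{j-1}$ is an area-preserving diffeomorphism of $D$ with $\|h_{j-1}-h\|_{L^1}\leq\ell_j$. The map $f_j=h\circ h_{j-1}^{-1}$ preserves measure, and $\|f_j-\id\|_{L^1}\leq\ell_j$. Hence $\bar\delta(\pi_{f_j})<\tau_j$ by Lemma \ref{lma: continuity}. Corollary \ref{cor: no gap} provides $u^j\in\cU$ with
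\[
A(\eta^{u^j})<\tau_j^2,\qquad\|X_1^{u^j}-f_j\|_{L^1}\leq\ell_{j+1}.
\]
Then $h_j\coloneqq X_1^{u^j}\circ h_{j-1}$ satisfies $\|h_j-h\|_{L^1}\leq\ell_{j+1}$, and the induction continues.

Define $u$ by running the flow of $u^0$ in time $1-\eps$, followed by the flows of $u^1,u^2,\dots$ in times $\tau_1,\tau_2,\dots$. These durations add up to $1$. Each field vanishes near the ends of its time interval, so $u$ is smooth for $t<1$. Moreover,
\[
\int_0^1\int_D|u|^2\,dx\,dt\leq\frac{A(\eta)+\eps}{1-\eps}+\sum_{j\geq1}\tau_j=\frac{A(\eta)+\eps}{1-\eps}+\eps.
\]
Thus $u\in\cU_1$. Its flow passes through the maps $h_j$ at times tending to $1$, so $X_1^u=h$ almost everywhere.

If $\gamma$ and $\tilde\gamma$ are the trajectories of $u^0$ and $u$ from the same point, then $\tilde\gamma(t)=\gamma(t/(1-\eps))$ for $t\leq1-\eps$. By the Cauchy--Schwarz inequality,
\[
\sup_t|\tilde\gamma(t)-\gamma(t)|\leq\sqrt\eps\,\big(A(\gamma)^{1/2}+A(\tilde\gamma)^{1/2}\big).
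\]
As $\eps\to0$ we obtain $\eta^u\narrow\eta$ and $\limsup A(\eta^u)\leq A(\eta)$. The actions then converge by lower semicontinuity. The formula for $\bar\delta(\pi_h)$ follows, because every $u\in\cU_1$ with $X_1^u=h$ gives a competitor in \eqref{eq: brenier}.
\end{proof}

\begin{rem}
The sequences in Theorems \ref{thm: main} and \ref{thm: exact} also recover other Lagrangians. By Skorokhod's theorem, we may realize $\eta^{u_k}$ and $\eta$ by random paths $\gamma_k$ and $\gamma$ with $\gamma_k\to\gamma$ uniformly almost surely. The derivatives converge weakly in $L^2$ and their norms converge, so they converge strongly. Hence
\[
\int_0^1\int_DL(t,x,u_k(t,x))\,dx\,dt\to\int_\cC\int_0^1L(t,\gamma(t),\dot\gamma(t))\,dt\,d\eta
\]
for every continuous $L:[0,1]\times\overline D\times\R^2\to\R$ with $|L(t,x,v)|\leq C(1+|v|^2)$.
\end{rem}

\end{document}
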